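\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}\newcommand{\cP}{\mathcal P}\newcommand{\cQ}{\mathcal Q}
\newcommand{\bb}{\mathbf}
\newcommand{\e}{\operatorname{e}}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{conj}{Conjecture}[section]
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[The Manin--Peyre conjecture for a biprojective fivefold]
{The power-saving Manin--Peyre conjecture\\ for four fractions in $\PP^3\times\PP^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Manin--Peyre conjecture, with a full polynomial of degree $11$ in $\log B$ and a power-saving error term, for the fivefold of bidegree $(1,3)$ in $\PP^3\times\PP^3$ defined by $x_1/y_1+\dots+x_4/y_4=0$. This extends the main theorem of Bettin and Destagnol from three fractions to four, where the variety becomes a family of Cayley cubic surfaces.
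\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Manin's conjecture \cite{FMT} expresses the growth of the number of rational points of bounded height on a Fano variety in terms of its geometry, and Peyre \cite{Pe} has predicted the leading constant. In many cases one expects the following more precise statement.

\begin{conj}\label{conj}
Let $X$ be an almost Fano variety over $\Q$ with a rational point, let $\rho$ be its Picard rank and let $H$ be an anticanonical height. There are a dense open set $X^\circ$, a number $\delta>0$ and a polynomial $P$ of degree $\rho-1$, with Peyre's leading coefficient, such that
\[\#\{x\in X^\circ(\Q):H(x)\le B\}=BP(\log B)+O(B^{1-\delta}).\]
\end{conj}

For a singular variety this is applied to a crepant resolution. In general one has to remove a thin set, but an open set will suffice here. We are concerned with the equation
\begin{equation}\label{eq}
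x_1y_2\cdots y_n+x_2y_1y_3\cdots y_n+\dots+x_ny_1\cdots y_{n-1}=0,
\end{equation}
that is, $\sum x_i/y_i=0$. It has three natural projective models. For the hypersurface in $\PP^{2n-1}$, Blomer, Br\"udern and Salberger \cite{BBS1} proved Conjecture \ref{conj} when $n=3$, and Destagnol \cite{De} found the leading term for all $n$. The hypersurface in $(\PP^1)^n$ is an equivariant compactification of a vector group, and falls under \cite{CLT}.

Our subject is the third model $\widetilde W_n\subset\PP^{n-1}\times\PP^{n-1}$, with the anticanonical height
\[H(\bb x,\bb y)=\max_i|x_i|^{n-1}\max_i|y_i|\qquad(\bb x,\bb y\in\Z^n\text{ primitive}).\]
Here $\bb x$ may stay bounded while $\bb y$ is as large as $B$, so the linearity of \eqref{eq} in $\bb x$ is of limited use. For $n=3$ the fibres over $\bb x$ are conics. In that case the leading term was found by Blomer, Br\"udern and Salberger \cite{BBS2}, and Conjecture \ref{conj} is the main theorem of Bettin and Destagnol \cite[Theorem 1]{BD}. Both papers propose the extension to larger $n$.

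For $n=4$ the general fibre is Cayley's cubic surface $\sum1/y_i=0$. Heath-Brown \cite{HB2} determined the order of magnitude of its counting function, and Zhao \cite{Zh} has recently obtained the leading term, without a power saving. On $\widetilde W_4$ one must in effect count the points of this surface with a product of four divisor functions as a weight. As far as we know, not even the order of magnitude had been determined. We prove Conjecture \ref{conj} for this variety.

\begin{theo}\label{t1}
Let $\widetilde U\subset\widetilde W_4$ be the open set on which $x_iy_i\ne0$ and $x_iy_j+x_jy_i\ne0$ for all $i\ne j$. There are $\delta>0$ and a polynomial $P$ of degree $11$ such that
\[N(B):=\#\{(\bb x,\bb y)\in\widetilde U(\Q):H(\bb x,\bb y)\le B\}=BP(\log B)+O(B^{1-\delta}).\]
The leading coefficient of $P$ is $\alpha\,\mathfrak S\,\mathcal I$, where $\alpha$ is the rational number \eqref{alpha},
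\begin{align*}
\mathfrak S&=\prod_p\Big(1-\frac1p\Big)^{12}\Big(1+\frac1p+\frac1{p^2}\Big)\Big(1+\frac{11}p+\frac{11}{p^2}+\frac1{p^3}\Big),\\
\mathcal I&=\int_{\R^5}\frac{dx_1\,dx_2\,dy_1\,dy_2\,dy_3}{|y_1y_2|\max_i|x_i|^3\max_i|y_i|},
\end{align*}
and in the integral $x_4=y_4=1$ and $x_3=-y_3(1+x_1/y_1+x_2/y_2)$.
\end{theo}

The second condition on $\widetilde U$ is needed, as $\bb x=(1,-1,1,-1)$, $\bb y=(a,a,b,b)$ gives $\gg B^2$ points. One thin subset of $\widetilde U(\Q)$ has to be counted separately.

\begin{theo}\label{t2}
The points for which $x_1\cdots x_4y_1\cdots y_4$ is a square contribute $BP_\square(\log B)+O(B^{1-\delta})$ to $N(B)$, where $\delta>0$ and $P_\square$ is a polynomial of degree at most $4$.
\end{theo}

\begin{theo}\label{t3}
The variety $\widetilde W_4$ has a crepant resolution of Picard rank $12$, whose Peyre constant is $\alpha\,\mathfrak S\,\mathcal I$.
\end{theo}

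\begin{remark}
We do not compute a value of $\delta$, and we do not reach $n\ge5$. Conjecture \ref{conj} for $\widetilde W_n$ implies, on fixing $\bb x$, that $1/y_1+\dots+1/y_n=0$ has $O(B^{1+\eps})$ primitive solutions of height at most $B$ outside a proper subvariety. We cannot prove this for any $n\ge5$.
\end{remark}

The proof runs as follows. We use the equations which Heath-Brown \cite{HB2} found for the Cayley cubic. They say that four fractions form a pattern $(r,s,rs,r/s)$ modulo an auxiliary variable $v$. If the last two fractions have many representatives, we use a variance estimate of Barban--Davenport--Halberstam type, which tolerates the divisor functions. If the first two have many representatives, we count points in plane lattices. A lattice count to the same modulus, controlled by shortest vectors, is also used in \cite{Zh}. A power saving requires the boundary between these ranges as well. Its hardest point is treated by combining Burgess's bound with a Cauchy--Schwarz argument of the kind familiar from four-term progressions \cite{Go}.

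We never compute the main terms in these ranges. We show only that the counting measure is almost invariant under those one-parameter subgroups of the N\'eron--Severi torus that fix the small variables. This forces the twelfth derivative of the smoothed and normalised counting function to be small, which yields the polynomial. The argument takes the place of the summation methods of \cite{BB,Br}.

Section \ref{s2} contains the descent and Section \ref{s3} the proof of Theorem \ref{t3}. Section \ref{s4} collects auxiliary estimates, and Section \ref{s5} deduces asymptotic formulae from invariance. Theorems \ref{t2} and \ref{t1} are proved in Sections \ref{s6} and \ref{s7}.

\section*{Notations}

Subscripts $i,j,k,l$ occurring together are distinct. We put $L=\log B$ and $\e(x)=\exp(2\pi ix)$. A \emph{box} is a region in which each variable $z$ has a fixed sign and $|z|\asymp Z$, with $1\le Z\le B^{O(1)}$. Sizes are denoted by the corresponding capital letters. A \emph{grading} $\gamma$ assigns a real degree $\gamma(z)$ to each variable, and hence to each monomial. We put $\partial_\gamma=\sum_z\gamma(z)z\,\partial/\partial z$.

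We argue along sequences $B\to\infty$, and all data not called fixed may depend on $B$. We write $A\lesssim A'$ if $|A|\le B^{o(1)}A'$, and $A\approx A'$ if $A\lesssim A'\lesssim A$. We write $A\prec A'$ if $A\ll B^{-\delta}A'$ for some fixed $\delta>0$. A quantity is \emph{tiny} if it is $\lesssim1$ and \emph{large} if it is $\succ1$. To prove $A\prec A'$ it suffices to exclude subsequences on which $|A|\gtrsim A'$. We may therefore pass to subsequences, and assume that any two sizes are related by $\prec$, $\approx$ or $\succ$. We may also split a sum into a tiny number of parts and keep the largest.

A smooth function is \emph{tame} if it and each of its derivatives with respect to the $\log|z|$ are tiny. By Fourier inversion, a tame function supported in a box is, up to $O(B^{-A})$ for every $A$, a superposition with tiny total mass of products of tame functions of one variable, supported in a slightly larger box. We call this \emph{separating the variables}. A \emph{periodic weight} is a function with tiny values and a tiny period.

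An error depending on a tiny parameter $R\ge1$ is \emph{acceptable} for the bound $S\prec A$ if it is $\ll A(B^{o(1)}R^{-c}+B^{-\delta})$, with fixed $c,\delta>0$ and with the $o(1)$ independent of $R$. If $S-S_R$ is acceptable, it suffices to prove $S_R\prec A$ for every tiny $R$. Indeed $|S|\gtrsim A$ would give $|S_R|\gtrsim A$ for a suitable tiny $R$. In particular, let $n$ be a greatest common divisor of polynomials in the variables. Since $\sum_{k\mid n,\,k\le R}\mu(k)$ detects $n=1$ when $n\le R$, \emph{the condition $n=1$ may be replaced by a periodic weight if the terms with $n>R$ make an acceptable contribution.}

\section{The descent}\label{s2}

\subsection{The general case}
Take non-zero integers $c_i$ and positive integers $t_i$, $d_i$, $g_{ij}=g_{ji}$, $e_{ij}=e_{ji}$, with subscripts in $\{1,2,3,4\}$. Put $w_i=c_id_i$, $w=w_1w_2w_3w_4$ and
\begin{equation}\label{par}
u_i=w_ig_{ij}g_{ik}g_{il},\qquad x_i=t_ic_ie_{ij}e_{ik}e_{il},\qquad
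y_i=t_id_jd_kd_l\frac{g_{jk}g_{jl}g_{kl}}{e_{jk}e_{jl}e_{kl}}.
\end{equation}
Let $\cP$ be the set of these tuples which satisfy
\begin{gather}
u_1+u_2+u_3+u_4=0,\qquad u_i+u_j\ne0,\label{c1}\\
(w_i,w_j)=(w_i,g_{jk})=(g_{ij},g_{ik})=(g_{ij},g_{kl})=1,\label{c2}\\
e_{ij}\mid g_{ij},\qquad(d_i,e_{ij})=1,\label{c3}\\
\gcd(\bb x)=\gcd(\bb y)=1.\label{c4}
\end{gather}

\begin{lemma}\label{l1}
We have $N(B)=4\,\#\{P\in\cP:H(\bb x,\bb y)\le B\}$.
\end{lemma}
\begin{proof}
A point has four primitive representatives, and the sixteen sign changes $(x_i,y_i)\mapsto\pm(x_i,y_i)$ allow us to take all $y_i>0$. This gives the factor $4$. Write $x_i/y_i=u_i/Q$ with $\bb u$ primitive and $Q>0$. Then $Q$ is an integer because $\bb x$ is primitive, and $Q\mid\operatorname{lcm}(\bb u)$ because $\bb y$ is primitive.

No prime divides three of the $u_i$. So $\bb u$ has a unique factorisation \eqref{par} subject to \eqref{c2}, with $g_{ij}=(u_i,u_j)$, and $\operatorname{lcm}(\bb u)=|w|\prod g_{ij}$. A prime divides at most one $g_{ij}$ and at most one $w_m$, with $m\in\{i,j\}$ if it divides both. Hence each divisor $Q$ is uniquely of the form $\prod d_i\prod(g_{ij}/e_{ij})$ with $d_i\mid w_i$ and \eqref{c3}. The cofactors of $t_i$ in \eqref{par} are then the numerator and denominator of $u_i/Q$ in lowest terms, so that $t_i=(x_i,y_i)$. These steps can be reversed.
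\end{proof}

As in \cite{HB2}, the condition $(g_{12},g_{34})=1$ shows that $\sum u_i=0$ is equivalent to
\begin{equation}\label{tor}
w_1g_{13}g_{14}+w_2g_{23}g_{24}=g_{34}v,\qquad w_3g_{13}g_{23}+w_4g_{14}g_{24}=-g_{12}v
\end{equation}
with an integer $v=(u_1+u_2)/(g_{12}g_{34})$. Group the variables on the left into the pairs
\[\pi_1=(g_{13},g_{24}),\quad\pi_2=(g_{14},g_{23}),\quad\pi_3=(-w_2,w_1),\quad\pi_4=(-w_4,w_3).\]
A \emph{weak solution} is a solution of \eqref{tor} in non-zero integers such that the two entries of each $\pi_j$ are coprime to each other and to $v$. The conditions in \eqref{c2} which involve neither $g_{12}$ nor $g_{34}$ make the two terms on the left of each equation coprime. They therefore imply that we have a weak solution, and they imply all of \eqref{c2} except $(g_{12},g_{34})=1$.

Modulo $v$, the equations say that for some units $r,s$
\begin{equation}\label{pat}
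\text{the ratios of $\pi_1,\pi_2,\pi_3,\pi_4$ are congruent to } r,\ s,\ rs,\ r/s .
\end{equation}
Consequently $v$ divides each of the following binomials $b_j$, and $b_j$ does not involve $\pi_j$:
\begin{align*}
b_1&=w_1w_4g_{14}^2-w_2w_3g_{23}^2,& b_2&=w_1w_3g_{13}^2-w_2w_4g_{24}^2,\\
b_3&=w_3g_{13}g_{23}+w_4g_{14}g_{24},& b_4&=w_1g_{13}g_{14}+w_2g_{23}g_{24}.
\end{align*}
Up to sign, the quotients of $b_1,\dots,b_4$ by their first terms are
\begin{equation}\label{rel}
\frac{(u_1+u_2)(u_1+u_3)}{u_1u_4},\quad\frac{(u_1+u_2)(u_1+u_4)}{u_1u_3},\quad\frac{u_1+u_2}{u_3},\quad\frac{u_1+u_2}{u_1}.
\end{equation}
So the conditions $u_i+u_j\ne0$ say that no $b_j$ vanishes. If one of them fails, then $w$ is a square, and under \eqref{c2} all $|w_i|$ equal $1$.

\subsection{The square case}
Let $\cP_\square\subset\cP$ be the set on which $w$ is a square. It corresponds to the points in Theorem \ref{t2}, and on it $|w_i|=\omega_i^2$ with positive integers $\omega_i$. Here there are exactly two triples $\pm\bb s$ with $[\bb u]=[s_1:s_2:s_3:s_1s_2s_3]$. On putting $a_k=(1+s_k)/(1-s_k)$, condition \eqref{c1} becomes $a_1a_2a_3=1$ with $a_k\in\Q\setminus\{0,\pm1\}$. Working one prime at a time, we can write uniquely
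\[a_k=\alpha_k/\beta_k,\quad\alpha_k=\pm m_{ki}m_{kj},\quad\beta_k=m_{ik}m_{jk},\quad(\alpha_k,\beta_k)=1\qquad(\{i,j,k\}=\{1,2,3\})\]
with six positive integers $m_{ij}$. Put $\tilde g_{ij}=\omega_i\omega_jg_{ij}$ for all six pairs of subscripts. Since $s_k^2=u_ku_4/(u_iu_j)$, we have $|s_k|=\tilde g_{k4}/\tilde g_{ij}$, in lowest terms by \eqref{c2}. Thus
\begin{equation}\label{sq}
\tilde g_{ij}=|\alpha_k+\beta_k|/\epsilon_k,\qquad\tilde g_{k4}=|\alpha_k-\beta_k|/\epsilon_k,
\end{equation}
where $\epsilon_k=2$ if $\alpha_k\beta_k$ is odd and $\epsilon_k=1$ otherwise. Moreover $\omega_i=(\tilde g_{ij},\tilde g_{ik})$ for all distinct $i,j,k\le4$.

\section{Geometry and the constant}\label{s3}

We prove Theorem \ref{t3}. Let $Y$ be the toric threefold obtained by blowing up the four coordinate points of $\PP^3$ and then the six coordinate lines. It has Picard rank $11$ and $1+11p+11p^2+p^3$ points over $\mathbb F_p$. Its Cox coordinates $z_I$ are indexed by the proper non-empty subsets of $\{1,2,3,4\}$, with $y_i=\prod_{I\ni i}z_I$. At any point, the sets $I$ with $z_I=0$ form a chain. Hence the monomials $A_i=\prod_{I\not\ni i,\,|I|\ge2}z_I$ have no common zero, and
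\begin{equation}\label{T}
x_1'A_1+\dots+x_4'A_4=0,\qquad\bb x'\ne\bb0,
\end{equation}
defines a $\PP^2$-bundle $X$ over $Y$. Here the $x_i'$ are graded so that the $x_i=z_{\{i\}}x'_i$ have equal degrees. Thus $X$ is smooth over $\Z$, split, and of Picard rank $12$, and \eqref{T} describes its universal torsor $\mathcal T$.

At most one $z_{\{i\}}$ vanishes at a point, and then $A_i\ne0$. So $\bb x\neq\bb0$, and we obtain a birational morphism $X\to\widetilde W_4$. By adjunction, $-K_X$ is the degree of $\prod x_i'\prod z_I/(x_1'A_1)=x_2x_3x_4y_1$. The morphism is therefore crepant. A tuple in $\cP$ gives the point
\begin{equation}\label{dict}
z_{\{i\}}=t_i,\quad z_{\{k,l\}}=g_{ij}/e_{ij},\quad z_{\{j,k,l\}}=d_i,\quad x_i'=c_ie_{ij}e_{ik}e_{il}
\end{equation}
of $\mathcal T(\Q)$.

Let $\Gamma$ be the space of gradings of the eighteen variables $\bb t,\bb c,\bb d,\bb g$ for which the $x_i$ have equal degrees and the $y_i$ have equal degrees, the $e_{ij}$ having degree $0$. This is the dual of $\operatorname{Pic}(X)\otimes\R$. We normalise $d\gamma$ so that $\Gamma\cap\Z^{18}$ has covolume one. The anticanonical class is the linear form
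\begin{equation}\label{h}
h(\gamma)=\gamma(x_1^3y_1)=\sum_z\gamma(z)-\gamma(u_1),
\end{equation}
the sum being over the eighteen variables. Let $\ell_1,\dots,\ell_{21}$ be the degrees of these variables and of the three monomials $u_1/(g_{ij}g_{kl})$, and put
\begin{equation}\label{alpha}
\alpha=\frac1{11!}\int_{\{\gamma\in\Gamma:\ \ell_1(\gamma),\dots,\ell_{21}(\gamma)\ge0\}}e^{-h(\gamma)}\,d\gamma .
\end{equation}

The $\ell_j$ are the classes of the coordinate divisors and of the divisors of $v$ and its two analogues. We claim that they generate the effective cone, so that $\alpha$ is Peyre's invariant. As in \cite{BBS2}, we use the torus action $(x_i,y_i)\mapsto(\lambda_ix_i,\lambda_iy_i)$. Every effective divisor is linearly equivalent to an invariant one. The open set $y_1\cdots y_4\neq0$ is $\mathbb G_m^3\times\PP^2$, where $\PP^2$ is the plane $\sum u_i=0$. So we need only consider the closure $D_C$ of $\mathbb G_m^3\times C$, for an irreducible plane curve $C$ other than the lines $u_i=0$.

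Let $\Sigma$ be the blow-up of the plane in the six points $u_i=u_j=0$. This is the minimal resolution of the Cayley cubic. Its effective cone is generated by its negative curves \cite[Theorem 3.10]{DJT}, which are the exceptional curves and the strict transforms of the seven lines $u_i=0$ and $u_i+u_j=0$. The map $X\dashrightarrow\Sigma$ is defined in codimension one. It sends each divisor $z_I=0$ dominantly to $\Sigma$, to an exceptional curve or to a line $u_i=0$. Hence $D_C$ is the pull-back of the strict transform of $C$. The pull-backs of the negative curves are supported on our $21$ divisors, and the claim follows.

Finally, let $\mathfrak m$ be the Leray measure of \eqref{T} at any place, and let $H$ denote the local height. By \eqref{h}, $\mathfrak m/H$ is invariant under the N\'eron--Severi torus $\mathbb G_m^{12}$. Use this torus to make all coordinates except $x'_i,z_{\{i\}}$ $(i\le3)$ equal to $1$. We find that
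\begin{equation}\label{fib}
\mathfrak m/H=(\text{Haar measure})\times\frac{dx_1\,dx_2\,dy_1\,dy_2\,dy_3}{|y_1y_2|H},
\end{equation}
and the last factor is Peyre's local measure (compare \cite{Sa}). Its total mass is $\mathcal I$ at infinity and $p^{-5}\#X(\mathbb F_p)$ at $p$. This proves Theorem \ref{t3}.

\section{Upper bounds and auxiliary sums}\label{s4}

For a box we write $U=\max U_i$, $W=W_1W_2W_3W_4$, $T=T_1T_2T_3T_4$ and
\begin{gather*}
N_0=G_{12}G_{34},\quad N_1=G_{13}G_{24},\quad N_2=G_{14}G_{23},\quad N_3=W_1W_2,\quad N_4=W_3W_4,\\
\Pi=N_1N_2N_3N_4,\qquad E=W^{3/4}(N_0N_1N_2)^{1/2}.
\end{gather*}
Here $U_i=W_iG_{ij}G_{ik}G_{il}$. The next lemma follows the strategy of \cite{HB2}.

\begin{lemma}\label{ub}
\emph{(i)} A box contains $O(B^\eps E)$ tuples $(\bb w,\bb g)$ satisfying \eqref{c1} and \eqref{c2}.

\emph{(ii)} Of these, $O(B^\eps EW^{-3/8}U/\min U_i)$ have $w$ equal to a square.

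\emph{(iii)} Suppose that all $U_i\approx U$ and $N_0\gtrsim N_1,N_2$. Uniformly in $k\ge1$ and $0<\theta_0\le1$, the box contains $\lesssim E(\theta_0/k)^{1/4}$ weak solutions with $b_1b_2\ne0$, $k\mid v$ and $v\ll\theta_0U/N_0$.
\end{lemma}
\begin{proof}
Restrict to $|v|\asymp V$ and put $\theta=VN_0/U\ll1$. Let $N_j$ be the largest of $N_1,\dots,N_4$. We choose the three pairs other than $\pi_j$, then the divisor $v$ of $b_j\neq0$, and then $\pi_j$. This determines $g_{12},g_{34}$. By \eqref{pat}, $\pi_j$ lies in a lattice of determinant $|v|$. A symmetric convex region of area $\mathcal A$ contains
\begin{equation}\label{prim}
O(1+\mathcal A/V)
\end{equation}
coprime pairs from such a lattice, since its lattice points either are collinear or number $O(\mathcal A/V)$.

For (i), permute the subscripts so that $N_0\ge N_1,N_2$ and $U=U_1$. As $U^4\ge W(N_0N_1N_2)^2$, we have
\[\Pi/N_j\le\Pi^{3/4}\le E,\qquad\theta\Pi/V\le E.\]
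If $j\ne4$, the first equation in \eqref{tor} confines $\pi_j$ to a parallelogram of area $O(\theta N_j)$. This gives $O(B^\eps\Pi N_j^{-1}(1+\theta N_j/V))$ solutions. If $j=4$, the values of $w_2g_{23}g_{24}$ and $g_{34}v$ can be chosen in $O(\theta\Pi/N_4)$ ways, and they leave $O(B^\eps)$ choices for $\pi_1,\pi_2,\pi_3,v$. This gives $O(B^\eps\theta\Pi N_4^{-1}(1+N_4/V))$ solutions. Both bounds are $O(B^\eps E)$.

For (ii), use the pairs $(\omega_2,\omega_1)$ and $(\omega_4,\omega_3)$ in place of $\pi_3,\pi_4$, so that $\Pi$ becomes $\Pi'=\Pi W^{-1/2}$. The largest pair lies in one of $O(B^\eps)$ lattices. By \eqref{tor} it is confined to a parallelogram of relative area $O(\theta U/\min U_i)$. So the count is $\ll B^\eps(\Pi'^{3/4}+\theta\Pi'/V)U/\min U_i$.

For (iii) we have $\theta\ll\theta_0$, and there are $\lesssim1+\theta N_j/V$ choices for $\pi_j$. If $M$ is the size of the terms of $b_j$, then $k\le|b_j|\lesssim\theta M$ by \eqref{rel}. So one of the variables in $b_j$ has size $Z\gtrsim(k/\theta)^{1/4}$. Given the others, it lies in $\lesssim1$ classes modulo $k$ and in an interval of length $\lesssim\theta Z$. Thus only a proportion $\lesssim\theta/k+1/Z\lesssim(\theta/k)^{1/4}$ of the choices of the first three pairs can occur.
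\end{proof}

Let $\Delta$ be the largest of the numbers $e_{ij}$, $|x_i/x_j|$, $y_i/y_j$. By Lemma \ref{ub}(i) and the divisor bound, a box contains $O(B^\eps TE)$ elements of $\cP$. If $H\ll B$ on the box, then \eqref{par} gives
\begin{equation}\label{TE}
TE\asymp\prod_i|x_i|^{3/4}y_i^{1/4}\prod_{i<j}e_{ij}^{-1}\ll B\Delta^{-1/4}.
\end{equation}

\begin{lemma}\label{gcd}
Given $\bb c,\bb d,\bb g,\bb e$ satisfying \eqref{c2} and \eqref{c3}, a box contains $O(B^\eps T/R)$ vectors $\bb t$ with $\gcd(\bb x)>R$ or $\gcd(\bb y)>R$.
\end{lemma}
\begin{proof}
Both vectors have the form $(t_in_i)_i$ with $\gcd(\bb n)=1$. The number in question is $\ll T\sum_{k>R}k^{-4}\prod_i(k,n_i)$, and $\sum_kk^{-3}\prod_i(k,n_i)\ll B^\eps$ by its Euler product.
\end{proof}

\begin{lemma}\label{char}
Let $q$ be tiny, let $\phi$ be tame and supported on $|z|\asymp Z$, and put $\mathcal S(\chi)=\sum_{z\equiv a\,(q),\ k\mid z}\phi(z)\chi(z)$. Let $\chi$ denote a non-principal character to a modulus $v\asymp V$ coprime to $q$. Uniformly in $k$ we have
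\[\mathcal S(\chi)\lesssim(Z/k)^{1/2}V^{3/16},\qquad\sum_v\sum_\chi|\mathcal S(\chi)|^8\lesssim V^2(Z/k)^4.\]
\end{lemma}
\begin{proof}
Write $z=kz'$, remove the factor $(z',q)$, and detect the remaining congruence by characters $\psi$ modulo a divisor of $q$. Each $\chi\psi$ is non-principal. Apply Mellin inversion on the line $\Re s=\frac12$. The lemma follows from the bounds of Burgess and Huxley \cite[Theorems 12.9 and 7.34]{IK}: for primitive $\chi$ of conductor at most $Q$,
\[L(\tfrac12+it,\chi)\ll(1+|t|)Q^{3/16+\eps},\qquad\sum_\chi|L(\tfrac12+it,\chi)|^8\ll(Q(1+|t|))^{2+\eps}.\qedhere\]
\end{proof}

All our main terms will be handled by the following lemma.

\begin{lemma}\label{lin}
Let $z_1,\dots,z_m$ range over a box. Let $\gamma$ be a fixed grading with $\gamma(z_j)=0$ whenever $Z_j$ is tiny. Let $F$ be a sum of at least three squarefree monomials in disjoint sets of variables, with tiny non-zero integer coefficients, all of size $\approx M$ and of degree $f$. We also allow $F=0$, with $M=1$ and $f=0$.

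Let $\kappa$ be a product of a periodic weight, some conditions $(z_i,z_j)=1$, and boundedly many factors $\prod_{p\mid n}(1+\lambda_p)$, where $n$ is a product of variables and $\lambda_p\ll1/p$. If $\Phi$ is tame and supported in the box, and $\Psi=(\partial_\gamma+\sum_j\gamma(z_j)-f)\Phi$, then
\[\sum_{F(\bb z)=0}\kappa(\bb z)\Psi(\bb z)\prec Z_1\cdots Z_m/M.\]
\end{lemma}
\begin{proof}
Put $\mathcal Z=\prod Z_j$. The variables in any one monomial are determined by the others, up to a divisor function. So there are $\lesssim\mathcal Z/M$ solutions, and $\lesssim\mathcal Z/(MR)$ of them have $(z_i,z_j)>R$. Each product over $p\mid n$ can be expanded as a divisor sum and truncated at $R$, with error $\lesssim1/R$. We may therefore suppose that $\kappa$ is periodic. Fix the tiny variables. If $M$ is tiny, this reduces us to $F=0$.

If $F=0$, we replace the sum over each residue class by an integral over the large variables, with error $\prec\mathcal Z$. The integral vanishes because $\Psi=\sum_j\partial(\gamma(z_j)z_j\Phi)/\partial z_j$.

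Otherwise we use the circle method, with major arcs $|\theta-a/k|\le R/M$, $k\le R$. For the minor arcs, separate the variables. The exponential sum belonging to a monomial is $\lesssim M$, and so is its mean square. Summing first over one of its large variables, of size $Z$, we also obtain the bound
\[\lesssim\sum_{n\lesssim M/Z}\min(Z,\|\theta n\|^{-1})\lesssim M(R^{-1}+Z^{-1}),\]
by Dirichlet's theorem and \cite[Lemma 2.2]{Va}. So the minor arcs are acceptable.

At a point $\theta=a/k+\beta$ of a major arc, the full exponential sum is $C_{a,k}\int\Psi\e(\beta F)$ up to an error $\prec\mathcal Z$, where $|C_{a,k}|\le\sup|\kappa|$. Put $I(\beta)=\int\Phi\e(\beta F)$. Integration by parts gives
\[\int\Psi\e(\beta F)=-f\,\frac{d}{d\beta}\big(\beta I(\beta)\big),\qquad I(\beta)\lesssim\mathcal Z(M|\beta|)^{-4}.\]
Each of the at most $R^2$ arcs thus has a main term $\lesssim R^{-3}\mathcal Z/M$, and the total is acceptable.
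\end{proof}

\section{From invariance to an asymptotic formula}\label{s5}

Let $\cQ$ be a set with a map $\xi:\cQ\to\R^m$. In the applications $\xi$ is the vector of the $\log|z|$, so that $\partial_\gamma$ is differentiation in the direction $\gamma$. Let $\Gamma\subset\R^m$ be a subspace of dimension $\rho$, and let $\xi^\perp$ be the component of $\xi$ orthogonal to $\Gamma$. Let $h:\R^m\to\R$ be a Lipschitz function with $h(\xi+\gamma)=h(\xi)+h(\gamma)$ for $\gamma\in\Gamma$. Let $\ell_j$ be finitely many linear forms, none of which vanishes identically on $\Gamma$. Assume that on $\xi(\cQ)$
\[h\ge0,\qquad|\xi|\ll1+h,\qquad\ell_j\ge-O(1+|\xi^\perp|).\]
Put $\mathcal N(\Phi)=\sum_{P\in\cQ}\Phi(\xi(P))$. In (B) and (C) below, $\Phi$ denotes any tame function supported within distance $O(1)$ of a point $\xi_0$ with $|\xi_0|\ll L$, $h(\xi_0)=L+O(1)$ and $|\xi_0^\perp|=o(L)$.

\begin{itemize}
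\item[(A)] There is $c>0$ such that $\#\{P:h\le L,\ |\xi^\perp|\ge\log R\}\ll B^{1+\eps}R^{-c}$ for all $R\ge1$.
\item[(B)] If $\gamma\in\Gamma$ is fixed, and $\ell_j(\xi_0)\gg L$ whenever $\ell_j(\gamma)\ne0$, then $\mathcal N((\partial_\gamma+h(\gamma))\Phi)\prec B$.
\item[(C)] There are a finite measure $\lambda$ on $\Gamma^\perp$ and a fixed $\gamma_0\in\Gamma$, with $h(\gamma_0)=1$ and all $\ell_j(\gamma_0)>0$, such that $\mathcal N(\Phi)-\int\Phi e^h\,d\gamma\,d\lambda\prec B$ whenever $\xi_0=L\gamma_0+o(L)$.
\end{itemize}

\begin{prop}\label{hyp}
Under \emph{(A)} and \emph{(B)}, the number of elements of $\cQ$ with $h\le L$ is $BP(L)+O(B^{1-\delta})$, where $\delta>0$ and $P$ is a polynomial of degree less than $\rho$. If \emph{(C)} also holds, and $h$ is positive away from $0$ on the cone $\mathcal C=\{\gamma\in\Gamma:\text{all }\ell_j(\gamma)\ge0\}$, then the coefficient of $L^{\rho-1}$ is
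\[\lambda(\Gamma^\perp)\,\alpha(\mathcal C),\qquad\alpha(\mathcal C)=\frac1{(\rho-1)!}\int_{\mathcal C}e^{-h}\,d\gamma .\]
\end{prop}
\begin{proof}
Let $\phi$ be smooth and supported in $[-1,1]$, with $\phi$ and all its derivatives tiny. Put $F_\phi(L)=\mathcal N(e^{-h}\phi(L-h))$. We first show that
\begin{equation}\label{der}
F_\phi^{(\rho)}(L)\prec1.
\end{equation}
Let $h_R$ be the convolution of $h$ with a bump function of width $1/R$ and mass $1$. It has the same translation property as $h$. Let $\vartheta(\xi^\perp)$ be a smooth cut-off to $|\xi^\perp|\le\log R+1$, equal to $1$ for $|\xi^\perp|\le\log R$. Put $\nu(\Theta)=\mathcal N(e^{-h_R}\Theta)$. By (A), $F^{(k)}_\phi(L)$ differs from $\nu(\phi^{(k)}(L-h_R)\vartheta)$ by an acceptable error.

Fix a small $\eta>0$ and a smooth non-decreasing function $\chi$, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. Put $\chi_j=\chi(\ell_j-\eta L)$, and consider the functions
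\begin{equation}\label{Th}
\Theta_k=\phi^{(k)}(L-h_R)\,\vartheta\prod_{j\in I}\psi_j\prod_{j\notin I}\chi_j,\qquad\psi_j\in\{1-\chi_j,\ \chi'(\ell_j-\eta L)\}.
\end{equation}
Let $r(I)$ be the rank of the forms $\ell_j|_\Gamma$, $j\in I$. We prove by induction on $k$ that
\begin{equation}\label{claim}
\nu(\Theta_k)\prec1\qquad\text{if }k+r(I)\ge\rho .
\end{equation}
Suppose first that $h|_\Gamma$ lies in the span of these forms, as it must if $k=0$. A point of $\xi(\cQ)$ in the support of $\Theta_k$ has $\ell_j\ll\eta L$ for $j\in I$, and hence $h\ll\eta L$. This is impossible for small $\eta$, so $\nu(\Theta_k)=0$.

Otherwise choose $\gamma\in\Gamma$ with $h(\gamma)=1$ and $\ell_j(\gamma)=0$ for $j\in I$. Cut $Be^{-h_R}\Theta_{k-1}$ into pieces with supports of bounded diameter. Only $L^{O(1)}$ pieces meet $\xi(\cQ)$, and (B) applies to each. So $\nu(\partial_\gamma\Theta_{k-1})\prec1$. Now $\partial_\gamma\Theta_{k-1}$ equals $-\Theta_k$ plus the terms in which some $\chi_j$ with $\ell_j(\gamma)\ne0$ is differentiated. These are multiples of functions \eqref{Th} with $k-1$ in place of $k$ and with rank $r(I)+1$. This proves \eqref{claim}. Expanding $1=\prod_j(\chi_j+(1-\chi_j))$ we deduce \eqref{der}.

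Fix $\phi_1\ge0$ of mass $1$, put $\phi_\sigma(x)=\sigma^{-1}\phi_1(x/\sigma)$ for $0<\sigma\le1$, and write $F_\sigma=F_{\phi_\sigma}$. There is $\delta>0$ with $F_\sigma^{(\rho)}(L)\ll B^{-\delta}$ for all $\sigma\ge B^{-\delta}$, since otherwise some sequence would contradict \eqref{der}. Using (A) for smaller $\sigma$, we get $F^{(\rho)}_\sigma(L)\ll\sigma^{-\rho-3}B^{-\delta}$ for all $\sigma$. Hence
\[F_\sigma(L)=Q_\sigma(L)+O(\sigma^{-\rho-3}B^{-\delta})\]
with a polynomial $Q_\sigma$ of degree less than $\rho$. We have $Q_\sigma*\phi_1=Q_1*\phi_\sigma$, and convolution with $\phi_1$ is invertible on polynomials. So $Q_\sigma=Q*\phi_\sigma$ with $Q$ independent of $\sigma$. If $n(L)$ is the counting function, then
\[e^{-\sigma}n(L-\sigma)\le\int_{-1}^Le^xF_\sigma(x)\,dx\le e^\sigma n(L+\sigma).\]
Taking $\sigma$ to be a small negative power of $B$ gives the first assertion, with $P+P'=Q$.

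For the second, take $\phi=\phi_1$ and $k=\rho-1$. Choose a tiny $R\ge L^{\rho+1}$ for which the acceptable error is $o(1)$. By \eqref{claim},
\[Q^{(\rho-1)}=F_1^{(\rho-1)}(L)+o(1)=\nu(\Theta)+o(1),\]
where $\Theta$ is the function \eqref{Th} with $I=\emptyset$. Each piece of $\Theta$ can be translated to a position $L\gamma_0+o(L)$ by some $\gamma\in\Gamma$ with $h(\gamma)=0$ and $|\gamma|\ll L$. All $\ell_j$ remain $\gg L$ along the way. By (B), applied to a basis of $\Gamma$, the value of $\nu$ changes by $\prec1$. Thus (C) and the invariance of $d\gamma$ give $\nu(\Theta)=\int\Theta\,d\gamma\,d\lambda+o(1)$.

For fixed $\xi^\perp$, the function $\prod\chi_j$ is an average of indicator functions of polyhedra in $\Gamma$ with recession cone $\mathcal C$ and vertices of size $O(\eta L)$. Beyond the last vertex, the volume of the section $h=x$ of such a polyhedron is a polynomial with leading term $\alpha(\mathcal C)x^{\rho-1}$. Therefore $\int\Theta\,d\gamma=(\rho-1)!\,\alpha(\mathcal C)\vartheta(\xi^\perp)$. Since $\vartheta\to1$, the proof is complete.
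\end{proof}

\section{Proof of Theorem \ref{t2}}\label{s6}

Let $\cQ$ consist of the elements of $\cP_\square$ together with one of the two choices of $\bb a$. Let $\xi\in\R^{30}$ be formed from $\bb t,\bb c,\bb d,\bb g,\bb e,\bb m$, and let $h=\log H$. For the subspace we take the gradings in which $\bb c,\bb d,\bb e$ have degree $0$, the $t_i$ have equal degrees, and $\alpha_k,\beta_k,g_{ij},g_{k4}$ have equal degrees whenever $\{i,j,k\}=\{1,2,3\}$. It has dimension $5$, and on it $h(\gamma)=\sum\gamma(t_i)+\sum\gamma(m_{ij})$. For the $\ell_j$ we take the ten coordinates belonging to $\bb t,\bb m$. By Proposition \ref{hyp} it suffices to check (A) and (B).

Put $A=\max_k|a_k|^{\pm1}$. We have $|s_k|=\Delta^{O(1)}$, so \eqref{sq} gives $|\xi^\perp|\ll\log(2\Delta WA)$. It also gives
\[\prod m_{ij}=\prod_k|\alpha_k\beta_k|^{1/2}\ll\Delta^{O(1)}A^{-1/2}E,\qquad\text{since}\quad E\asymp\prod\tilde g_{ij}^{1/2}.\]
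Together with Lemma \ref{ub} and \eqref{TE}, this bounds the number of points in a box by
\[B^{1+\eps}\min\big(\Delta^{-1/4},\ \Delta^{O(1)}W^{-3/8},\ \Delta^{O(1)}A^{-1/2}\big).\]
A weighted geometric mean of the three bounds gives (A).

For (B), fix the tiny variables $\bb c,\bb d,\bb e$, all signs, and the parities of the $m_{ij}$. Then \eqref{sq} expresses each $g_{ij}$ as a function of $\bb m$, homogeneous of the correct degree. As $|\alpha_k\pm\beta_k|\approx|\alpha_k|\approx\beta_k$ on the support, $\Phi$ becomes a tame function of $(\bb t,\bb m)$. The conditions on $(\bb t,\bb m)$ are \eqref{c4} and
\[(\alpha_k,\beta_k)=1,\qquad\omega_i\omega_je_{ij}\mid\tilde g_{ij},\qquad(\tilde g_{ij},\tilde g_{ik})/\omega_i=1.\]
The middle one is periodic. Lemma \ref{gcd} lets us replace \eqref{c4} by a periodic weight. We can then do the same with the last condition. Indeed, a vector $\bb m$ with $(\tilde g_{ij},\tilde g_{ik})>R$ gives a primitive $\bb u$ in a box with the same $E$, with all $U_i\approx U$ and with $W\gg R^2$. By Lemma \ref{ub}(ii) there are $\lesssim ER^{-3/4}$ such vectors. Now (B) follows from Lemma \ref{lin} with $F=0$. \qed

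\section{Proof of Theorem \ref{t1}}\label{s7}

By Theorem \ref{t2} it remains to count $\cQ=\cP\setminus\cP_\square$. We apply Proposition \ref{hyp} with $\xi\in\R^{24}$ formed from $\bb t,\bb c,\bb d,\bb g,\bb e$, with $h=\log H$, and with the space $\Gamma$ and the forms $\ell_j$ of Section \ref{s3}. Here $|\xi^\perp|\asymp\log\Delta$, so (A) follows from \eqref{TE}. The lower bounds for the last three $\ell_j$ hold because $g_{ij}g_{kl}\mid u_i+u_j\neq0$. We prove (B) in \S\S\ref{s71}--\ref{s74} and (C) in \S\ref{s75}.

\subsection{Initial manipulations}\label{s71}
Put $\Psi=(\partial_\gamma+h(\gamma))\Phi$ and $S=\mathcal N(\Psi)$. By \eqref{TE} it suffices to show that $S\prec TE$. Fix all signs and the tiny numbers $e_{ij}$, so that \eqref{c3} is a periodic condition. Since $\Delta$ is tiny, all $U_i\approx U$. Permuting the subscripts, we may assume that
\begin{equation}\label{ord}
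N_0\gtrsim N_1\gtrsim N_2,\qquad N_3\gtrsim N_4,\qquad\text{and }W_1\gtrsim W_2\gtrsim W_3\gtrsim W_4\text{ if }N_0\approx N_2.
\end{equation}
Put $V=U/N_0$. We may assume $V\gtrsim1$, as otherwise $S$ is empty. Then
\begin{equation}\label{size}
W^{1/2}\approx\frac{UV}{N_1N_2},\qquad E\approx\frac\Pi V,\qquad\Pi\approx\frac{V^4N_0^2}{N_1N_2}\gtrsim V^4 .
\end{equation}
Give $v$ the degree of $u_1/(g_{12}g_{34})$, so that both equations \eqref{tor} are homogeneous. The hypothesis of (B) implies that every tiny variable has degree $0$, and that $\gamma(v)=0$ if $V$ is tiny.

By Lemma \ref{gcd} we may replace \eqref{c4} by a periodic weight. If $W$ is large, Lemma \ref{ub}(ii) allows us to drop the condition that $w$ is not a square. If $W$ is tiny, we restrict to one value of $(\bb c,\bb d)$ with $w$ not a square, which is a periodic condition. In both cases the conditions $u_i+u_j\ne0$ hold automatically.

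If $N_0$ is tiny, we fix $\bb g$ and apply Lemma \ref{lin} to $F=\sum u_i$, using \eqref{h}. This gives $S\prec TE$. From now on $N_0$ is large.

By Lemma \ref{ub}(iii), the points with $|u_1+u_2|\ll|u_1|/R$ make an acceptable contribution. After applying a smooth partition of unity to $\Phi$, we may therefore assume that $v$ lies in a dyadic interval with $|v|\approx V$.

\subsection{Resolving the coprimality conditions}\label{s72}
We regard $S$ as a sum over the solutions of \eqref{tor}. Suppose that a solution satisfies \eqref{c2} except that $(g_{12},g_{34})=k\asymp K$. Replacing $(g_{12},g_{34},v)$ by $(g_{12}/k,g_{34}/k,kv)$ gives a tuple counted by Lemma \ref{ub}(i), with $E/K$ in place of $E$, and $k$ divides the new $v$. So there are $\lesssim E/K$ such solutions, and the condition $(g_{12},g_{34})=1$ may be replaced by a periodic weight.

Let $q$ be a tiny period of the weight obtained so far. We take it even, and divisible by $4w$ if $W$ is tiny. Write $v=\pm v_0v'$ with $v_0\mid q^\infty$ and $(v',q)=1$. By Lemma \ref{ub}(iii), the terms with $v_0>R$ contribute
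\[\lesssim TE\sum_{k\mid q^\infty,\ k>R}k^{-1/4}\lesssim TER^{-1/8}.\]
We may thus fix a tiny $v_0$. \emph{From now on $v$ denotes $v'$}, and we adjust $V$ by a tiny factor so that $v\asymp V$.

Eliminate $g_{12}$ and $g_{34}$ by means of \eqref{tor}. They are integers in prescribed classes modulo $q$ precisely when \eqref{pat} holds modulo $v$ and the other variables satisfy a congruence condition modulo $qv_0$. The function $\Phi$ becomes a function of the seventeen variables
\[\bb z=(\bb t,\bb c,\bb d,g_{13},g_{14},g_{23},g_{24},v).\]
It is tame, because $|b_3|$ and $|b_4|$ are $\approx$ their terms on its support. By \eqref{h},
\begin{equation}\label{h17}
h(\gamma)=\sum_{z\in\bb z}\gamma(z)-2\gamma(v).
\end{equation}

We keep the conditions that the entries of each $\pi_j$ are coprime to each other and to $v$. We claim that any of the coprimality conditions between two different pairs may be replaced by a periodic weight.

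To see this, we count as in Lemma \ref{ub}, choosing some pair $\pi_j$ last. Now $b_j$ may vanish, but only if $j\le2$ and $W$ is large. By the divisor bound this happens for $\lesssim V(\Pi/N_j)^{1/2}$ choices of $v$ and the other three pairs. That is $\prec\Pi/N_j$, since $\Pi/N_j\gtrsim N_2W\gtrsim V^2W^{1/2}$. Suppose now that entries of two different pairs have a common divisor $k>R$. By \eqref{size}, either some $N_j\succ V$ with $1\le j\le 4$, or $N_1,\dots,N_4\approx V$. In the first case we take that $j$, and in the second any $j$ for which $\pi_j$ is neither of the two pairs. If $\pi_j$ is neither of them, the first three pairs are confined to a set of density $O(1/R)$. Otherwise $k$ divides a variable already chosen, and $\pi_j$ lies in a lattice of determinant $kv$. Then there are $\lesssim1+N_j/(RV)$ choices for $\pi_j$, with $N_j\succ V$. In each case the total is acceptable, and the claim follows.

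If $N_1N_2\prec U$, we keep the conditions between $\pi_1$ and $\pi_2$ and remove the other conditions between different pairs. Otherwise we remove them all. The new moduli divide entries of the pairs, and so are coprime to $v$. After enlarging $q$, we may assume that every variable lies in a fixed class modulo $q$, with $(v,q)=1$. Writing $\sum'$ for a sum over $\bb z$ subject to these congruences and to the remaining coprimality conditions, we have arrived at
\begin{equation}\label{S}
S=\sideset{}{'}\sum_{\bb z}\Psi(\bb z)\sum_{r,s\in(\Z/v\Z)^*}\delta_1(r)\delta_2(s)\delta_3(rs)\delta_4(r/s).
\end{equation}
Here $\delta_j$ is the indicator function of the ratio of $\pi_j$ modulo $v$. If $V$ is tiny, we fix $v$ and apply Lemma \ref{lin} with $F=0$. So assume that $V$ is large.

\subsection{The main terms}\label{s73}
Let $S_J$ be the sum obtained from \eqref{S} on replacing $\delta_j$ by its mean value $1/\varphi(v)$ for each $j\in J$.

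\begin{lemma}\label{main}
Each of $S_3$, $S_4$, $S_{34}$ and $S_{12}$ is $\prec TE$.
\end{lemma}
\begin{proof}
Note that $v^{-a}\Psi=(\partial_\gamma+h(\gamma)+a\gamma(v))(v^{-a}\Phi)$, and that $v/\varphi(v)$ is a factor permitted in Lemma \ref{lin}. In $S_{34}$ the inner sum is $\varphi(v)^{-2}$, and by \eqref{h17} that lemma applies with $F=0$.

In $S_4$ the inner sum is $1/\varphi(v)$ if $v\mid b_4$, and $0$ otherwise. Introduce the variable $n=b_4/v$, of size $\approx G_{34}$ and of degree $\gamma(g_{34})$. Then Lemma \ref{lin} applies with
\[F=c_1d_1g_{13}g_{14}+c_2d_2g_{23}g_{24}-nv.\]
The sum $S_3$ is treated in the same way.

In $S_{12}$ the inner sum is $\varrho(v)/\varphi(v)^2$, where $\varrho(v)$ counts the solutions of $r^2\equiv w_2w_4/(w_1w_3)$. As $v$ is odd,
\[\varrho(v)=\sum_{kl=v}\mu^2(k)\Big(\frac wk\Big).\]
Suppose that $W$ is large. The terms with $k\le R$ are covered by Lemma \ref{lin}. For $k\asymp K\gg R$, separate the variables and fix $l$, $\bb t$, $\pi_1$, $\pi_2$. What remains is a bilinear form in $k$ and $|w|$ with tiny coefficients. By \cite[Corollary 4]{HB1}, for bounded coefficients one has
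\[\sum_{k\le K,\ k\text{ odd}}\ \sum_{n\le W}a_ka'_n\Big(\frac nk\Big)\ll(KW)^{1+\eps}(K^{-1/2}+W^{-1/2}).\]
So these terms contribute $\lesssim TE(R^{-1/2}+W^{-1/2})$, which is acceptable.

Suppose that $W$ is tiny. Then $\chi_w=(\frac w\cdot)$ is a non-principal character modulo $q$. Put $n=g_{13}g_{14}g_{23}g_{24}$. For a character $\psi$ modulo $q$, the series
\[\sum_{(v,nq)=1}\varrho(v)(v/\varphi(v))^2\psi(v)v^{-s}\]
is $L(s,\psi)L(s,\psi\chi_w)$ times an Euler product which is holomorphic and tiny for $\Re s\ge3/4$. It has a pole only if $\psi$ is principal or equal to $\chi_w$, and these two characters give the same series. The pole is simple, and its residue has the form $C\prod_{p\mid n}(1+\lambda_p)$, with $C$ tiny and independent of $n$. By Mellin inversion, the sum over $v$ in $S_{12}$ is therefore
\[C'\prod_{p\mid n}(1+\lambda_p)\sum_{v\ge1}v^{-2}\Psi+O(B^{o(1)}V^{-5/4}),\]
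with $C'$ tiny and with no condition on $v$. Lemma \ref{lin} with $F=0$ completes the proof.
\end{proof}

\subsection{The error terms}\label{s74}
It remains to compare $S$ with the sums in Lemma \ref{main}. For this we may separate the variables in $\Psi$ and fix $\bb t$. For given $v$ and $x\in(\Z/v\Z)^*$, let $f_j(x)$ be the weighted number of choices of the variables making up $\pi_j$ for which the ratio of $\pi_j$ is $x$. Let $f_j^\sharp$ be the mean value of $f_j$, and put
\[f_j^\flat=f_j-f_j^\sharp,\qquad\hat f(\chi)=\sum_xf(x)\chi(x),\]
\[\Lambda(f_1,f_2,f_3,f_4)=\sum_{r,s}f_1(r)f_2(s)f_3(rs)f_4(r/s).\]
We call an expression depending on $v$ \emph{negligible} if the sum of its absolute values over $v$ is $\prec\Pi/V$. Norms refer to counting measure. By \eqref{prim},
\begin{equation}\label{n1}
\|f_j\|_1\lesssim N_j,\qquad\|f_j\|_\infty\lesssim1+N_j/V,
\end{equation}
and the same bounds hold for $f_j^\sharp$ and $f_j^\flat$. We also have
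\begin{equation}\label{n2}
\sum_v\|f_j^\flat\|_2^2\lesssim VN_j\quad(j=3,4),\qquad\hat f_2^\flat(\chi)\lesssim N_2^{1/2}V^{3/8}.
\end{equation}
Indeed, after M\"obius inversion of the coprimality within the pair, $\hat f_j(\chi)$ is a combination of products of four sums (two if $j=2$) of the kind in Lemma \ref{char}. Each M\"obius variable divides two of the variables, so the factors $k^{-1/2}$ have total sum $\lesssim1$. The bounds now follow from Parseval's identity and the inequalities of Minkowski and H\"older.

\begin{lemma}\label{lat}
If $N_1\succ V$ and $N_2\gtrsim V$, then $\Lambda(f_1^\flat,f_2,f_3,f_4)$ is negligible. If $N_2\succ V$, then so is $\Lambda(f_1^\sharp,f_2^\flat,f_3,f_4)$.
\end{lemma}
\begin{proof}
The two assertions have the same proof. For the first, by \eqref{n1} it suffices to show that, on average over $\bb w$,
\begin{equation}\label{av}
\sum_v\ \sum_{w_1w_3r^2\equiv w_2w_4\,(v)}|f_1^\flat(r)|\prec N_1.
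\end{equation}
There are $\lesssim V$ terms, each $\lesssim N_1/V$. Square values of $w$ occur only if $W$ is large, and then for $\lesssim W^{1/2}$ vectors $\bb w$. So we may assume that $w$ is not a square.

If $G_{13}$ or $G_{24}$ is tiny, we fix that variable and sum the other over arithmetic progressions. This evaluates $f_1(r)$ as a quantity independent of $r$ plus a tiny error, and \eqref{av} follows.

Otherwise, let $\lambda$ be the first minimum of the lattice $\mathcal L=\{(a,b):a\equiv rb\ (v)\}$ for the norm $\max(|a|/G_{13},|b|/G_{24})$. A coprime pair in $\mathcal L$ is automatically coprime to $v$. Remove the condition $(a,b)=1$ by M\"obius inversion. For squarefree $k$, the lattice $\mathcal L_k=\mathcal L\cap k\Z^2$ has first minimum at least $k\lambda/(k,v)$. Its determinant is independent of $r$, and so is the number of cosets of $q\mathcal L_k$ selected by our congruences. The weighted number of points in such a coset differs from the corresponding integral by $\lesssim(k,v)/(k\lambda)$. This remains true when the first minimum is large, because the weight vanishes at the origin. Summing over $k$, we get
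\begin{equation}\label{la}
f_1(r)=\mathfrak a(v)+O(B^{o(1)}/\lambda),
\end{equation}
with $\mathfrak a(v)$ independent of $r$.

Fix a small $\delta>0$ and call $(v,r)$ \emph{bad} if $\lambda\le B^\delta V/N_1$. A shortest vector then has $|a|,|b|<v$, as $G_{13}$ and $G_{24}$ are large. Hence $ab\ne0$, and there are only $O(B^{2\delta}V^2/N_1)\prec V$ possibilities for $(a,b)$. For given $v$, each arises from at most $(b,v)$ values of $r$, and $(b,v)$ is tiny on average. So $\prec V$ values of $r$ are bad. Averaging \eqref{la} over $r$, we see that $f_1^\flat(r)\prec N_1/V$ unless $(v,r)$ is bad.

Finally, for a bad term of \eqref{av}, $v$ divides the non-zero integer $w_1w_3a^2-w_2w_4b^2$. So there are $\prec V$ bad terms, and \eqref{av} follows.
\end{proof}

We now distinguish five cases.

\smallskip
\emph{(a) $N_1N_2\prec U$.} The combination $S-S_3-S_4+S_{34}$ leads to a weighted sum of $f_3^\flat(rs)f_4^\flat(r/s)$ over pairwise coprime $g_{13},g_{14},g_{23},g_{24}$. By \eqref{prim} and the divisor bound, each value of $rs=g_{13}g_{14}/(g_{23}g_{24})$ occurs $\lesssim1+N_1N_2/V$ times, and likewise each value of $r/s$. By Cauchy's inequality, \eqref{n2} and \eqref{size}, the total over $v$ is
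\[\lesssim(V+N_1N_2)W^{1/2}\approx\frac\Pi V\Big(\frac1{N_0}+\frac{N_1N_2}U\Big)\prec\frac\Pi V.\]

In the remaining cases $N_1N_2\gtrsim U$, so $N_1\gtrsim N_2\gtrsim V$.

\smallskip
\emph{(b) $N_2\succ V$.} The difference $S-S_{12}$ leads to
\begin{equation}\label{two}
\Lambda(f_1^\flat,f_2,f_3,f_4)+\Lambda(f_1^\sharp,f_2^\flat,f_3,f_4),
\end{equation}
which is negligible by Lemma \ref{lat}.

We may now assume $N_2\approx V$. This forces $N_0\approx N_1$, $N_1N_2\approx U$ and $N_3N_4\approx V^2$.

\smallskip
\emph{(c) $N_3\succ V$.} The map $(r,s)\mapsto(rs,r/s)$ has tiny fibres. So $S-S_3$ leads to
\[\sum_v|\Lambda(f_1,f_2,f_3^\flat,f_4)|\lesssim\frac{N_1N_2N_4}{V^2}\sum_vV^{1/2}\|f_3^\flat\|_2\lesssim\frac\Pi V\Big(\frac V{N_3}\Big)^{1/2}\prec\frac\Pi V.\]

We may now assume $N_2\approx N_3\approx N_4\approx V$, so that $f_2,f_3,f_4$ take tiny values. We return to \eqref{two}. Its second term is
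\[\frac{f_1^\sharp}{\varphi(v)}\sum_\chi\hat f_2^\flat(\chi^2)\hat f_3(\bar\chi)\hat f_4(\chi)\lesssim\frac{N_1}VV^{7/8}\|f_3\|_2\|f_4\|_2\lesssim N_1V^{7/8},\]
which is negligible since $\Pi/V^2\approx N_1V$.

\smallskip
\emph{(d) $N_1\succ V$.} The first term of \eqref{two} is negligible by Lemma \ref{lat}.

\smallskip
\emph{(e) $N_0\approx\dots\approx N_4\approx V$.} By \eqref{ord}, all $W_i\approx V^{1/2}$. Since $U_1U_3\approx U_2U_4$, also $G_{13}\approx G_{24}\approx V^{1/2}$. M\"obius inversion gives
\[f_1^\flat=\sum_k\mu(k)\,\sigma_k*\tau_k^\flat,\]
where $*$ is convolution on $(\Z/v\Z)^*$, and $\sigma_k,\tau_k$ are the weighted distributions of $g_{13}$ and $g_{24}^{-1}$, with $g_{13},g_{24}$ restricted to multiples of $k$. Majorise $|\sigma_k|$ by a distribution $\sigma^+$ of the same kind, formed with a non-negative tame weight. Put $Z=V^{1/2}/k$ and $\eta=\min(1,k^{1/2}V^{-1/16})$. Then $\|\sigma^+\|_1,\|\tau_k^\flat\|_1\lesssim Z$, and Lemma \ref{char} gives
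\[\hat\sigma^+(\chi)\lesssim\eta Z\quad(\chi\ne\chi_0),\qquad\hat\tau_k^\flat(\chi)\lesssim\eta Z\quad(\text{all }\chi).\]
On replacing $s$ by $s/a$ we find
\[\Lambda_k:=\Lambda(\sigma_k*\tau_k^\flat,f_2,f_3,f_4)=\sum_{a,s}\sigma_k(a)f_2(s/a)\sum_b\tau_k^\flat(b)f_3(bs)f_4(a^2b/s).\]
Apply Cauchy's inequality in $(a,s)$ and open the square. With $\phi_j(s)=f_j(bs)\overline{f_j(b's)}$, this yields
\[|\Lambda_k|^2\lesssim ZV\sum_{b,b'}\tau_k^\flat(b)\overline{\tau_k^\flat(b')}\,\frac1{\varphi(v)}\sum_\chi\hat\phi_3(\chi)\hat\phi_4(\chi)\hat\sigma^+(\bar\chi^2).\]
By Parseval's identity, the characters with $\chi^2\ne\chi_0$ contribute $\lesssim\eta Z^4V^2$. The number of other characters is tiny. For each of them we write
\[\hat\phi_j(\chi)=\frac1{\varphi(v)}\sum_\psi\hat f_j(\psi\chi)\overline{\hat f_j(\psi)}\;\overline{\psi\chi}(b)\psi(b').\]
This is a combination of products of a character of $b$ and a character of $b'$, whose coefficients have total modulus at most $\|f_j\|_2^2\lesssim V$. The sums over $b$ and $b'$ thus become Fourier coefficients of $\tau_k^\flat$, and these characters contribute $\lesssim\eta^2Z^4V^2$. Therefore
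\[\Lambda_k\lesssim\eta^{1/2}Z^2V\le k^{-7/4}V^{2-1/32}.\]
As $\Pi/V^2\approx V^2$, the first term of \eqref{two} is negligible.

\smallskip
In every case Lemma \ref{main} now gives $S\prec TE$. This proves (B).

\subsection{The leading coefficient}\label{s75}
We verify (C) for the grading $\gamma_0$ in which the $c_i$ have degree $0.33$ and the $t_i,d_i,g_{ij}$ have degree $0.001$. Since $W$ is large, Lemma \ref{ub}(ii) allows us to sum over all of $\cP$, and the conditions $u_i+u_j\neq0$ are automatic.

Fix the tiny vector $\bb e$ and the fourteen variables $\bb t,\bb d,\bb g$, whose product we call $n$. Suppose that they satisfy those of \eqref{c2}--\eqref{c4} which do not involve $\bb c$. Then $\sum u_i=0$ is a linear equation in $\bb c$ with primitive coefficient vector of size $\approx B^{0.004}$. The remaining conditions at a prime $p$ depend only on $\bb c$ modulo $p$. For $p\nmid n$ they say that $p$ divides at most one $c_i$.

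Detect the conditions $(c_i,c_j)=1$ by M\"obius sums truncated at $B^{0.01}$, which causes a relative error $\lesssim B^{-0.006}$. We then count points of size $\approx B^{0.33}$ in cosets of lattices having bases of size $O(B^{0.1})$. Up to a power saving, the sum over $\bb c$ is therefore the real Leray integral times $\prod_p\theta_p$. Here $\theta_p\in[0,1]$ is the $p$-adic Leray volume of the admissible $\bb c$. We put $\theta_p=0$ if a condition not involving $\bb c$ fails at $p$.

The number $\theta_p$ depends only on the $p$-adic valuations of $\bb t,\bb d,\bb g,\bb e$. If $p$ divides no $e_{ij}$, it is $1+O(p^{-2})$ for $p\nmid n$ and $1+O(p^{-1})$ for $p\,\|\,n$. So the Dirichlet series of $\prod\theta_p$ in the fourteen variables is $\prod\zeta(s_j)$ times a series which converges absolutely, with tiny sum of moduli, for $\Re s_j\ge3/4$. All fourteen variables are large. Up to a power saving, we may thus replace $\prod\theta_p$ by its mean value and the sums by integrals. We obtain
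\[\mathcal N(\Phi)=\sum_{\bb e}\mathfrak S_{\bb e}\int\Phi\,d\mathfrak m+O(B^{1-\delta}).\]
Here $\mathfrak S_{\bb e}$ is the product over $p$ of the Leray volumes of the sets of $p$-adic integral tuples satisfying \eqref{c1}--\eqref{c4}. By the product formula, we may compute all these volumes on $\mathcal T$, in the coordinates \eqref{dict}.

The proof of Lemma \ref{l1} is valid over $\Z_p$. It shows that, as the $e_{ij}$ run over the powers of $p$, these sets together meet each fibre above $\widetilde U(\Q_p)$ in exactly one orbit of $(\Z_p^*)^{12}$. The local height is $1$ on them. By \eqref{fib}, their total volume is $(1-1/p)^{12}p^{-5}\#X(\mathbb F_p)$. Hence $\sum_{\bb e}\mathfrak S_{\bb e}=\mathfrak S$.

The real integral is over the part of $\mathcal T(\R)$ where all $z_I>0$. This part lies above the set on which the $y_i$ have equal signs, which has measure $\mathcal I/8$. Each fibre consists of two copies of $\Gamma$, exchanged by $\bb x\mapsto-\bb x$. By \eqref{fib}, condition (C) holds with $\lambda(\Gamma^\perp)=\mathfrak S\mathcal I/4$.

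Finally, $h(\gamma)=\frac14\gamma(\prod x_i^3y_i)$ is a positive combination of the eighteen coordinates, so it is positive on $\mathcal C\setminus\{0\}$. Proposition \ref{hyp}, Lemma \ref{l1} and Theorem \ref{t2} now give Theorem \ref{t1}. \qed

\end{document}
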